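\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3.2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\IC}{\mathbb C}\newcommand{\IQ}{\mathbb Q}\newcommand{\IZ}{\mathbb Z}
\newcommand{\IP}{\mathbb P}\newcommand{\IL}{\mathbb L}\newcommand{\IG}{\mathbb G}
\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}\newcommand{\cS}{\mathcal S}\newcommand{\cY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fj}{\mathfrak j}
\newcommand{\fm}{\mathfrak m}\newcommand{\fs}{\mathfrak s}\newcommand{\sU}{\mathsf U}
\newcommand{\Var}{\mathrm{Var}}\newcommand{\Eu}{\mathrm{Eu}}\newcommand{\pt}{\mathrm{pt}}
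\newcommand{\Sp}{\mathrm{Sp}_8(\mathbb F_2)}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Num}{Num}\DeclareMathOperator{\at}{at}

\begin{document}

\title[Artin--Mumford solids and Reye congruences]{Reye congruences classify very general Artin--Mumford solids up to birational equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a very general Artin--Mumford double solid is birational to another Artin--Mumford double solid if and only if their Reye congruences are isomorphic.
\end{abstract}

\maketitle

\section{Introduction}

Let \(W\) be a web of quadrics in \(\IP^3\) over \(\IC\). We always assume that \(W\) is \emph{regular}: it has no base points, and a line along which one member is singular lies on no other member. The singular members then form a quartic surface with ten nodes, the \emph{symmetroid} of \(W\). The double cover \(X(W)\) of \(W\cong\IP^3\) branched along the symmetroid is an \emph{Artin--Mumford solid}.

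The lines lying on a pencil of members of \(W\) form a smooth Enriques surface \(R(W)\), the \emph{Reye congruence} of \(W\) \cite{Cos}. It is \emph{nodal}, meaning that it contains a \((-2)\)-curve. Martin, Mezzedimi and Veniani \cite{MMV} proved that every nodal Enriques surface arises from this construction, once singular congruences are allowed.

The threefolds \(X(W)\) were among the first unirational varieties shown to be irrational \cite{AM}. They depend on nine parameters, and the usual invariants do not say which of them are birational to each other. Their intermediate Jacobians vanish, their Brauer groups are all \(\IZ/2\), and they are not birationally rigid. We show that, for very general \(W\), the Reye congruence is a complete birational invariant.

\begin{theorem}\label{thm:main}
Let \(W\) be a very general web and let \(W'\) be any regular web. Then \(X(W)\) and \(X(W')\) are birational if and only if \(R(W)\cong R(W')\).

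Up to isomorphism, exactly \(13056\) Artin--Mumford solids are birational to \(X(W)\). Their symmetroids are obtained from that of \(W\) by successive cubic Cremona transformations centered at four nodes.
\end{theorem}

These Cremona transforms and their number go back to Coble \cite{Cob}. The new assertion is that there are no others. Evidence for it comes from derived categories: a resolution of \(X(W)\) shares a semiorthogonal component with \(R(W)\) \cite{IK,HT}, and this component determines \(R(W)\) \cite{LNSZ}. However, this does not give a birational invariant of \(X(W)\).

We deduce Theorem~\ref{thm:main} from a Torelli theorem in the Grothendieck ring of varieties. As usual, \(\IL\) is the class of the affine line.

\begin{theorem}\label{thm:L}
Let \(S\) be a very general nodal Enriques surface and let \(S'\) be any nodal Enriques surface. If \([S]-[S']\) is congruent modulo \(\IL-1\) to a combination of classes of curves and points, then \(S\cong S'\). In particular, this holds if \(\IL^n([S]-[S'])=0\) for some \(n\), that is, if \(S\) and \(S'\) are L-equivalent in the sense of \cite{KS}.
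\end{theorem}

Hodge structures cannot detect this, since they are the same for all Enriques surfaces. (For the torsion in the Chow motive of special Enriques surfaces, see \cite{HN}.) Our tool is a relative form of the \emph{atoms} of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}, which rest on Iritani's blow-up formula \cite{Iri}. Atoms have been used to prove irrationality, for nodal quartic double solids in \cite{CKPZ}. Gromov--Witten invariants do not change under deformation, so to distinguish members of one family we apply them to the total space of the family. There they count special fibers, as in the work of Maulik and Pandharipande \cite{MP}.

The proof is organized as follows. In Section~\ref{sec:prelim}, we show that birational solids satisfy the hypothesis of Theorem~\ref{thm:L}. For very general \(S\), this relation spreads out to a correspondence on a moduli space \(M\) of marked Reye congruences. In Sections~\ref{sec:atoms} and~\ref{sec:fib}, we extract two pieces of information from such a relation between families: the degree of the Hodge bundle, and the numbers of fibers with an additional \((-2)\)-curve. In Section~\ref{sec:nodal}, we show that the divisors of \(M\) parametrizing these fibers are negative, and that the units on their complement generate \(\IC(M)\). In Section~\ref{sec:proof}, we conclude that the correspondence only changes the marking. Section~\ref{sec:cremona} treats the Cremona transformations.

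\begin{remark}
The argument needs \(W\) to move in a complete family, so it gives no information on a particular web defined over \(\overline\IQ\). It also does not address stable birational equivalence.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

This section passes from double solids to Enriques surfaces and collects what we need about periods.

\begin{definition}
For an algebraically closed field \(k\supseteq\IC\), let \(\cI\subseteq K_0(\Var_k)\) be the subgroup generated by the ideal \((\IL-1)\) and the classes of varieties of dimension at most \(1\). We write \(S\approx S'\) if \([S]-[S']\in\cI\).
\end{definition}

The next proof uses the variety of lines studied in \cite{IK} and \cite{Bea}. The idea of obtaining such relations from birational maps appears in \cite{HL}.

\begin{proposition}\label{prop:approx}
If \(X(W)\) and \(X(W')\) are birational, then \(R(W)\approx R(W')\).
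\end{proposition}

\begin{proof}
Let \(\cF=\{(Q,\ell)\in W\times\IG(1,3)\mid \ell\subseteq Q\}\). A line lying on a net of members of \(W\) would contain a base point. Hence \(\cF\to\IG(1,3)\) is a \(\IP^1\)-bundle over \(R(W)\) and an isomorphism elsewhere, and \([\cF]=[\IG(1,3)]+\IL[R(W)]\).

The other projection factors through \(X(W)\). The fiber over a node consists of two planes. Over the smooth locus \(X^\circ\) we get a smooth conic bundle \(\cF^\circ\), with Brauer class \(\alpha\). Thus \([\cF^\circ]-[R(W)]\in\cI\).

An open subset of \(\cF^\circ\) is the complement of a surface in \(\IG(1,3)\). So \(\Br(\cF^\circ)=0\) and \(\Br(X^\circ)=\{0,\alpha\}\). The exceptional quadrics in the blow-up of the nodes of \(X(W)\) are simply connected, so \(\alpha\) extends to this blow-up. A birational map therefore identifies \(\alpha\) with the corresponding class \(\alpha'\).

Let \(V\subseteq X^\circ\) and \(V'\subseteq X'^\circ\) be the largest open subsets identified by the map. The two conic bundles have isomorphic fibers over every scheme point of \(V\cong V'\), so \([\cF^\circ|_V]=[\cF'^\circ|_{V'}]\). Every surface in \(X^\circ\setminus V\) is birationally ruled, by Abhyankar's lemma. The class \(\alpha\) vanishes at its generic point, because it extends to a smooth projective model. It vanishes at the other points of \(X^\circ\setminus V\) by Tsen's theorem. Hence the rest of \(\cF^\circ\) has class \((1+\IL)[X^\circ\setminus V]\in\cI\). The same holds for \(W'\).
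\end{proof}

For the following facts on periods, see \cite{Nam,DK,Kon}. Let \(\sU\) be the hyperbolic plane and \(E_{10}=\sU\oplus E_8\). The K3 lattice \(\Lambda\) contains \(E_{10}(2)\) with orthogonal complement \(N\cong\sU\oplus E_{10}(2)\), and gluing identifies \(N^*/N\) with \(E_{10}/2E_{10}\). We write \(\pi^*x\in\Lambda\) for the image of \(x\in E_{10}\). A \emph{root} is a vector of norm \(-2\).

\begin{definition}
A \emph{color} is one of the \(496\) non-isotropic elements of \(E_{10}/2E_{10}\). A \emph{Coble vector} is a root of \(N\). A \emph{nodal vector} is a vector \(w\in N\) with \(w^2=-4\) and \(w/2\in N^*\). Its color is the class of \(w/2\).
\end{definition}

Fix a nodal vector \(w_0\), of color \(r\), and let \(\cD\) be a component of the period domain of \(w_0^\perp\subseteq N\). Let \(O\subseteq\mathrm O(N)\) be the stabilizer of \(\cD\), and let \(\Gamma\subseteq O\) be the subgroup acting trivially on \(N^*/N\). The variety \(M=\cD/\Gamma\) has dimension \(9\). Its Baily--Borel compactification \(\overline M\) has boundary of dimension \(1\), and the Hodge class \(\lambda\) is ample on \(\overline M\).

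The points of \(\cD\) orthogonal to no Coble vector are periods of nodal Enriques surfaces. All nodal Enriques surfaces occur, and \(O\)-equivalent points give isomorphic surfaces.

We use Allcock's description of \(N\) \cite{All}. The lattice \(K=N^*(2)\cong\sU^2\oplus D_8\) is the even sublattice of \(I=\sU^2\oplus\langle-1\rangle^8\). We have \(N=2K^*\) and \(\mathrm O(N)=\mathrm O(I)\). The halves of the Coble and nodal vectors are the vectors of \(I\) of norm \(-1\) and \(-2\), respectively. This gives the following facts.
\begin{itemize}
\item If two Coble vectors, or two nodal vectors with orthogonal colors, span a negative definite lattice of rank \(2\), then they are orthogonal.
\item A Coble vector \(\delta\) cuts out a hyperplane of \(\cD\) if and only if \(\delta.w_0=0\) or \(\delta.w_0=\pm2\). We speak of Coble hyperplanes of the \emph{first} and \emph{second kind}. They come from one and two pairs \(\pm\delta\), respectively. Those of the second kind are also the hyperplanes cut out by nodal vectors of color \(r\), each by one pair \(\pm w\).
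\item There are \(255\) \emph{even} colors \(t\ne r\), with \(t.r=0\), and \(240\) \emph{odd} ones. A nodal vector \(w\) of color \(t\neq r\) cuts out a hyperplane if and only if \(w.w_0=0\) in the even case and \(w.w_0=\pm2\) in the odd case. This hyperplane is not a Coble hyperplane, and together with \(t\) it determines \(\pm w\).
\end{itemize}

Choose a neat subgroup \(\Gamma_1\subseteq\Gamma\) of finite index, normal in \(O\), such that all these hyperplanes have smooth images in \(M_1=\cD/\Gamma_1\). The \emph{Coble divisor} \(\Delta\subseteq M_1\) is the image of \(\sum_{\pm\delta}\delta^\perp\), so its components have multiplicity \(1\) or \(2\). For \(t\ne r\), the \emph{nodal divisor} \(\cN_t\subseteq M_1\) is the reduced divisor given by the nodal vectors of color \(t\). For odd \(t\), we have \(\cN_t=\cN_{t+r}\).

\begin{lemma}\label{lem:orbits}
The following hold.
\begin{enumerate}
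\item The group \(O\) acts on \(M\) through a faithful action of \(\mathrm{Sp}(r^\perp/r)=\Sp\). This action is transitive on the even nodal divisors and on the odd ones.
\item The Coble hyperplanes of each kind have irreducible image in \(M\).
\item Each \(\cN_t\) has irreducible image in \(M\).
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(b_1,\dots,b_8\) be the basis of \(\langle-1\rangle^8\), and take \(w_0/2=b_1-b_2\). Its complement in \(K\) is \(\sU^2\oplus D_6\oplus A_1\). In this lattice, the Coble hyperplanes of the two kinds have primitive normal vectors of divisibility \(2\) and norm \(-4\) and \(-2\). In both cases, the norm determines the class of half the vector in the discriminant group. By Eichler's criterion \cite[Proposition~3.3]{GHS}, \(O\) is transitive on each kind.

The hyperplanes \(b_3^\perp\) and \(b_1^\perp\) represent the two kinds. They are preserved by the reflections in the roots of \(\sU^2\oplus D_5\oplus A_1\) and \(\sU^2\oplus D_6\), respectively. Both lattices map onto \(r^\perp\subseteq K/2K^*\), and, using \(\sU^2\) to adjust norms, one finds roots of all \(255\) even colors in each. The reflections in these roots induce all transvections of \(r^\perp/r\). So the stabilizer of either hyperplane surjects onto \(\Sp\).

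The kernel of \(O\to\Sp\) is generated by \(\Gamma\) and the reflection in \(w_0\). The elements of \(O\) acting trivially on \(\cD\) are generated by this reflection and \(-1\in\Gamma\). This proves (2), and (1) follows from Witt's theorem.

For (3), let \(w\) of color \(t\) cut out a hyperplane, with \(w.w_0\ge0\). The saturation of \(E_{10}(2)\oplus\langle w_0,w\rangle\) in \(\Lambda\) depends only on \(t\), as a lattice with these marked generators. It has a primitive embedding in \(\Lambda\) whose complement contains \(\sU\), obtained by taking two roots of colors \(r\) and \(t\) in the summand \(E_{10}(2)\) of \(N\). Its primitive embedding is therefore unique \cite[Theorem~1.14.4]{Nik}. So any two choices of \(w\) differ by an isometry of \(\Lambda\) fixing \(E_{10}(2)\) and \(w_0\). After composing with \(-1\) on \(\sU\) if necessary, this isometry preserves \(\cD\) and lies in \(\Gamma\).
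\end{proof}

Choose a chamber of the Weyl group of \(E_{10}\). Let \(\rho\) be its \emph{Weyl vector}, which has product \(1\) with each of the ten simple roots. By the Torelli theorem, \(M_1\) carries a family of K3 surfaces with rational double points, polarized by \(\pi^*\rho\). It has an involution \(\iota\) acting by \(1\) on \(E_{10}(2)\) and by \(-1\) on \(N\). We denote the quotient family by \(\cS_\rho\to M_1\). The elements of \(E_{10}\) define \(\IQ\)-Cartier classes on \(\cS_\rho\). The Galois group of \(M_1\to M\) acts on \(\cS_\rho\), and we may take these classes to be invariant.

\begin{lemma}\label{lem:family}
Let \(C\to M_1\) be a morphism from a smooth curve whose image is not contained in \(\Delta\), and let \(Y_0\to C\) be the pullback of \(\cS_\rho\).
\begin{enumerate}
\item The threefold \(Y_0\) is \(\IQ\)-factorial and terminal, its fibers are integral, and \(K_{Y_0}\) is the pullback of a \(\IQ\)-divisor on \(C\).
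\item Let \(\beta\) be a simple root of color \(t\ne r\). A fiber carrying an effective \(1\)-cycle of class \(\beta\) lies over \(\cN_t\).
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(c\) be an irreducible curve on the minimal resolution of one of the K3 surfaces, and write \(2c=\pi^*v+w\) with \(w\in N\). Then \(4c^2=2v^2+w^2\), and \(w^2<0\) unless \(w=0\). Since \(c^2\geq-2\) and \(E_{10}(2)\) has no roots, we get
\begin{equation}\label{eq:v}
v^2\ge-2,\quad\text{with equality only if \(w\) is nodal and has the color of \(v\).}
\end{equation}
If \(\rho.v=0\), then \(v=0\). So the contracted curves are pairwise orthogonal Coble vectors, and they give nodes fixed by \(\iota\). There are no other fixed points, since a fixed point in the smooth locus would persist in nearby fibers. Hence \(Y_0\) has isolated singularities, and its fibers are integral with quotient singularities. It is terminal by inversion of adjunction. Every Weil divisor is \(\IQ\)-linearly equivalent to a class of \(E_{10}\) plus fibers, and (1) follows.

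For (2), pull the cycle back to the K3 surface. The vectors \(v\) of its components add up to \(2\beta\). Each has \(v^2\geq-2\) and \(\rho.v>0\), so it is a non-negative combination of simple roots. Thus \(v=\beta\), and \eqref{eq:v} applies.
\end{proof}

\begin{lemma}\label{lem:coble}
Consider two morphisms \(\operatorname{Spec}\IC[[s]]\to M_1\) sending the generic point outside \(\Delta\). If the geometric generic fibers satisfy \(S\approx S'\), then both or neither send the closed point into \(\Delta\).
\end{lemma}

\begin{proof}
By Bittner's presentation \cite{Bit}, the length of the torsion subgroup of \(H^*(Y,\IZ)\), for \(Y\) smooth and projective, defines an additive map \(K_0(\Var_\IC)\to\IZ\). It vanishes on \(\cI\) and takes the value \(2\) on Enriques surfaces.

The motivic volume \cite{NS} is a ring homomorphism fixing \(\IL\). It sends the generic fiber of a semistable model to \(\sum_J(1-\IL)^{|J|-1}[D_J^\circ]\), a sum over the strata of the special fiber. In particular, it sends \(\cI\) to \(\cI\).

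If the closed point maps outside \(\Delta\), the volume is the class of an Enriques surface. Otherwise, the special fiber of \(\cS_\rho\) is a rational surface with singularities of type \(\frac14(1,1)\). The semistable reduction is then a flower pot \cite{Mor}, whose components are all rational, so the volume lies in \(\cI\).
\end{proof}

\section{Atoms over a base}\label{sec:atoms}

In this section, \(B\) is a smooth connected projective variety. We attach to varieties over \(B\) an additive invariant modeled on \cite{KKPY}.

Let \(f\colon Y\to B\) be a morphism from a smooth connected projective variety. Let \(\phi_a\) be a homogeneous basis of \(H^{\mathrm{ev}}(Y)=H^{\mathrm{ev}}(Y,\IC)\) with \(\phi_0=1\), and put \(\tau=\sum\tau_a\phi_a\). The fiberwise quantum product and the Euler element are given by
\[
\int_Y(x\star y)z=\sum_{d,n}\frac{Q^d}{n!}\langle x,y,z,\tau,\dots,\tau\rangle_{0,n+3,d},\qquad
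\Eu=c_1(Y)+\sum_a\Big(1-\frac{\deg\phi_a}2\Big)\tau_a\phi_a .
\]
Here \(d\) runs over the effective classes modulo torsion with \(f_*d=0\). For \(\xi\in H^2(B)\), the divisor axiom gives \(\xi\star x=\xi\cup x\), where we omit \(f^*\) from the notation.

Put \(\deg Q^d=2c_1(Y).d\) and \(\deg\tau_a=2-\deg\phi_a\). Let \(R_Y\) be the domain spanned by the homogeneous series
\[
\sum_d Q^de^{\tau.d}P_d(\tau)
\]
in which the \(P_d\) are polynomials. It contains the structure constants of \(\star\), by the divisor and dimension axioms. Let \(\Omega_Y\) be an algebraic closure of its fraction field, and put \(A(Y)=(H^{\mathrm{ev}}(Y)\otimes\Omega_Y,\star)\).

\begin{definition}
An \emph{atom over \(B\)} is a finite-dimensional commutative local algebra \(A\) over an algebraically closed field \(\Omega\supseteq\IC\), together with an element \(\Eu\in A\) and a linear map \(H^2(B)\to A\). Two atoms are \emph{equivalent} if they become isomorphic after embedding their fields, over \(\IC\), in a common field. We denote by \(\at(Y)\) the sum of the local factors of \(A(Y)\) in the free abelian group on the equivalence classes.
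\end{definition}

\begin{theorem}[{\cite[Theorems 1.1 and 5.18, Corollary 1.2]{Iri}}]\label{thm:iritani}
Let \(\widetilde Y\to Y\) be the blow-up of a smooth connected subvariety \(Z\) of codimension \(c\ge2\), with exceptional divisor \(E\). Put \(k=\IC(\!(q^{-1/(2c-2)})\!)\). Send the Novikov monomials \(Q^d\) of \(\widetilde Y\) and of \(Z\) to
\[
Q^{d_Y}q^{-E.d}\quad\text{and}\quad Q^{d_Y}q^{-c_1(N_{Z/Y}).d/(c-1)},
\]
where \(d_Y\) is the image of \(d\) in \(Y\). There is a change of variables \(\tilde\tau\mapsto(\tau,\varsigma_1,\dots,\varsigma_{c-1})\) over \(k[[Q,\tilde\tau]]\), preserving degrees and parity, with the following properties. The quantum connection of \(\widetilde Y\) is isomorphic to the sum of the pulled back quantum connections of \(Y\) and of \(c-1\) copies of \(Z\). The Jacobian is an isomorphism of big quantum cohomology algebras, and it preserves the Euler elements.
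\end{theorem}

\begin{proposition}\label{prop:measure}
The map \(\at\) extends to an additive map on \(K_0(\Var/B)\), and \(\at(\IL x)=\at(x)\).
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{eq:blowup}
\at(\widetilde Y)=\at(Y)+(c-1)\at(Z).
\end{equation}
In Theorem~\ref{thm:iritani}, set to zero the odd coordinates and all \(Q^d\) with \(f_*d\ne0\). For \(\xi\in H^2(B)\), the quantum connection includes the operator \(\xi Q\partial_Q+z^{-1}\xi\star\). The derivation \(\xi Q\partial_Q\colon Q^d\mapsto(\xi.d)Q^d\) is now zero. So the isomorphism of connections commutes with multiplication by \(\xi\), which means that the Jacobian sends \(\xi\) to \((\xi,\dots,\xi)\).

It remains to check that the substitutions from \(R_{\widetilde Y}\), \(R_Y\) and \(R_Z\) to the domain \(k[[Q,\tilde\tau]]\) are injective. For \(\widetilde Y\), this holds because \(d_Y\) and \(E.d\) determine \(d\). Take a non-zero element of \(R_Z\). Among the classes \(d_Y\) with \(P_d\neq0\), choose one, \(d_0\), of minimal ample degree. The coefficient of \(Q^{d_0}\) in the image is a finite sum
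\[
\sum_{d_Y=d_0}q^{m_d}e^{\varsigma.d}P_d(\varsigma),\qquad \varsigma=\varsigma_j|_{Q=0}.
\]
Since the Jacobian is invertible, the components of \(\varsigma-\varsigma(0)\) are part of a coordinate system of \(k[[\tilde\tau]]\). Distinct exponentials are linearly independent over polynomials, so the sum is not zero. The same argument applies to \(Y\), and \eqref{eq:blowup} follows.

Next, let \(V\) be a vector bundle of rank \(c\ge2\) on \(Z\). In \(Y=\IP(V\oplus\mathcal O)\times\IP^1\), consider \(Z\times0\subseteq Z\times\IP^1\), embedded by the zero section. Blow up the smaller center and then the strict transform of the larger one. We get the same variety by blowing up the larger center and then the preimage \(\IP(V)\) of the smaller one, which has codimension \(2\). Comparing the two by \eqref{eq:blowup} gives \(\at(\IP(V))=c\at(Z)\). Both claims now follow from Bittner's presentation of \(K_0(\Var/B)\) by blow-up relations \cite[Section~5]{Bit}.
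\end{proof}

\section{Atoms of Enriques fibrations}\label{sec:fib}

An \emph{Enriques fibration} is a morphism \(f\colon Y\to B\) of smooth connected projective varieties whose general fiber \(S\) is an Enriques surface. The goals of this section are Propositions~\ref{prop:hodge} and~\ref{prop:NL}, which compare two such fibrations.

\begin{definition}
Two Enriques fibrations over \(B\) are \emph{related} if, for some dense open \(U\subseteq B\), the difference of their classes in \(K_0(\Var/U)\) is congruent modulo \(\IL-1\) to a combination of \([U]\) and classes of smooth projective families of connected curves.
\end{definition}

Let \(B'\subseteq B\) be a smooth subvariety transversal to \(f\). The moduli stacks of genus zero stable maps to the fibers over \(B'\) are obtained by base change, and their virtual classes by Gysin pullback \cite{BF}. So restriction to \(f^{-1}(B')\) is a homomorphism for \(\star\), where \(Q\) and \(\tau\) are specialized accordingly. Let \(\pt\) be the class of a point of \(B\). It is a polynomial in \(H^2(B)\), so it acts on every atom.

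\begin{lemma}\label{lem:mainatom}
For an Enriques fibration, exactly one local factor \(A\) of \(A(Y)\) satisfies \(\pt\cdot A\ne0\). We call it the \emph{main atom}. Related fibrations have equivalent main atoms.
\end{lemma}

\begin{proof}
Rational curves on \(S\) have virtual dimension \(-1\), so the quantum cohomology of \(S\) is its ordinary cohomology, a local ring. Hence all primitive idempotents of \(A(Y)\) but one restrict to zero on \(S\), and these are killed by \(\pt\). If \(h\) is ample on \(Y\), then \(\pt\), \(\pt\cup h\) and \(\pt\cup h^2\) are independent. So the remaining factor has \(\dim(\pt\cdot A)\ge3\).

This dimension is at most \(2\) for the atoms of a variety whose general fiber is a point or a connected curve. It is \(0\) for a variety which does not dominate \(B\). The last claim thus follows from Proposition~\ref{prop:measure}.
\end{proof}

Now let the base be a curve \(C\), and let \(\varepsilon\) be the class of a fiber. We say that \(Y\to C\) is \emph{standard} if there is a birational morphism \(\mu\colon Y\to Y_0\) over \(C\) such that
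\begin{itemize}
\item \(Y_0\) is projective, \(\IQ\)-factorial and terminal, with \(K_{Y_0}\equiv\kappa\varepsilon\) for some \(\kappa\in\IQ\);
\item \(\mu\) is an isomorphism over the smooth locus of \(Y_0\).
\end{itemize}
The exceptional locus \(E=\bigcup E_i\) is then a divisor lying over finitely many points, and \(K_Y\equiv\kappa\varepsilon+\sum a_iE_i\) with all \(a_i>0\).

Since \(S\) has no holomorphic forms of positive degree, \(h^{2,0}(Y)=0\). So \(H^2(Y)=P\oplus\langle E_i\rangle\), where \(P\) is spanned by pullbacks of divisors on \(Y_0\). Let \(P^\vee\) and \(P^\perp\) be the annihilators in \(H^4(Y)\) of \(\langle E_i\rangle\) and of \(P\). Extending scalars to \(\Omega_Y\), put
\[
\fa=P\oplus P^\vee\oplus H^6(Y),\qquad\fb=\langle E_i\rangle\oplus P^\perp\oplus H^6(Y).
\]

\begin{lemma}\label{lem:split}
The subspaces \(\fa\) and \(\fb\) are ideals of \(A(Y)\), and \(\fa\star\fb=0\). On \(\fa\), the product is the cup product, except that for \(x,y\in P\) we have
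\[
x\star y=x\cup y+\sum_{0\neq d\in P^\vee,\ d.\varepsilon=0}n_d\,(x.d)(y.d)\,Q^de^{\tau.d}\,d\ \in P^\vee .
\]
Here \(n_d\) is the genus zero invariant of class \(d\) without insertions.
\end{lemma}

\begin{proof}
We claim that all genus zero invariants of a class \(d\ne0\) with \(d.\varepsilon=0\) vanish unless \(d\in P^\perp\) or \(d\in P^\vee\). We may compute them symplectically \cite{LT}.

Choose a closed neighborhood of \(E\) in which every compact complex curve lies in \(E\). Let \(J\) be a tame almost complex structure which is the given complex structure on this neighborhood and a small generic perturbation of it elsewhere. By Gromov compactness, we may assume that every \(J\)-sphere of area at most that of \(d\) has an effective class. So the components of a \(J\)-holomorphic stable map of class \(d\) have degree \(0\) over \(C\).

Consider a simple sphere, of class \(d'\), which underlies such a component and is not contained in \(E\). It meets the region where \(J\) is generic, so it is regular \cite[Chapter~3]{MS}. It moves in a family of real dimension \(2c_1(Y).d'\), hence \(\sum a_iE_i.d'\le0\). By positivity of intersections, it is disjoint from \(E\). A stable map is connected, so it lies in \(E\) or is disjoint from \(E\). This proves the claim.

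If \(d\in P^\perp\), all algebraic stable maps of class \(d\) land in \(E\). The classes of \(\fa\) restrict to zero on \(E\); for \(P^\vee\), use \(H^4(E)=\bigoplus H^4(E_i)\). So the invariants with an insertion from \(\fa\) vanish. If \(d\in P^\vee\), then \(c_1(Y).d=0\). Only divisor insertions contribute, and the \(E_i\) give zero. So the invariants with an insertion from \(\fb\) vanish.

As \(\fa\cup\fb=0\), we get \(\fa\star\fb=0\) and the stated product. Thus \(\fa\) is an ideal, and so is its orthogonal complement \(\fb\) for the Poincar\'e pairing.
\end{proof}

We do not compute \(\fb\). Instead, we use an argument familiar from the decomposition of cubic forms \cite{Har}. Let \(A\) be a finite-dimensional local algebra with maximal ideal \(\fm\) and socle \(\fs\subseteq\fm\), and put \(\fj=\{x\in\fm\mid x\fm\subseteq\fs\}\). A \emph{splitting} of \(A\) is a pair of ideals \(\fa,\fb\supseteq\fs\) with \(\fa+\fb=\fm\) and \(\fa\fb=0\). Then \(\fa\cap\fb=\fs\), and the projection \(\sigma\) of \(\fm/\fs\) onto \(\fa/\fs\) satisfies \(\sigma(xy)=\sigma(x)y=x\sigma(y)\).

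\begin{lemma}\label{lem:commute}
The projections \(\sigma,\sigma'\) of two splittings induce commuting endomorphisms of \(\fm/\fj\).
\end{lemma}

\begin{proof}
Both preserve \(\fj/\fs\), the annihilator of \(\fm/\fs\). For \(x,y\in\fm/\fs\), we have
\[
\sigma\sigma'(x)\,y=\sigma'(x)\sigma(y)=\sigma'(x\sigma(y))=\sigma'(\sigma(x)y)=\sigma'\sigma(x)\,y.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:hodge}
Related standard Enriques fibrations over a curve have the same \(\kappa\).
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:split}, \(\fa+\fb\) is a maximal ideal of \(A(Y)\), and a power of it kills \(\fa\). So \(\fa\) injects into the corresponding local factor. Since \(\varepsilon\in\fa\), this factor is the main atom \(A\). It is a Frobenius algebra, so its socle is the line \(H^6(Y)\), and the images of \(\fa\) and \(\fb\) form a splitting.

We have \(P^\vee\oplus H^6(Y)\subseteq\fj\). On the other hand, \(\varepsilon\notin\fj\), since its product with an ample class of \(Y_0\) is a non-zero element of \(P^\vee\). The residue of \(\Eu\) in \(A/\fm\) is \(\tau_0\), and in \(\fm/\fj\) we have
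\[
\sigma(\varepsilon)=\varepsilon,\qquad\sigma(\Eu-\tau_0)=-\kappa\varepsilon .
\]
By Lemma~\ref{lem:mainatom}, the second fibration gives a second splitting of \(A\), after extending scalars. It satisfies the same formulas with \(\sigma'\) and \(\kappa'\). Applying \(\sigma\sigma'=\sigma'\sigma\) to \(\Eu-\tau_0\) gives \(\kappa=\kappa'\).
\end{proof}

Next, let \(f\colon\cY\to B\) be an Enriques fibration over a surface. We assume that it is \emph{marked} by a map \(E_{10}\to H^2(\cY,\IQ)\) inducing an isometry onto \(\Num(S)\).

\begin{definition}
A smooth connected curve \(C\subseteq B\) transversal to \(f\) is \emph{good} if \(Y=f^{-1}(C)\) is a standard Enriques fibration and \(P=\IC\varepsilon\oplus(E_{10}\otimes\IC)\).
\end{definition}

For a good curve, the classes \(d\in P^\vee\) with \(d.\varepsilon=0\) are the images of the classes \(\beta\in E_{10}\otimes\IQ=H_2(S,\IQ)\). We write \(n_\beta(C)\) for their invariants, and we put
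\[
y_C(x)=\int_Yx^3+\sum_{\beta\neq0} n_\beta(C)(x.\beta)^3Q^\beta e^{\tau.\beta}.
\]
This is a cubic form on \(E_{10}\) with coefficients in \(R_\cY\).

\begin{proposition}\label{prop:NL}
Let \(\cY\) and \(\cY'\) be related marked Enriques fibrations over a surface, and let \(C_1,C_2\) be good for both. If \(y_{C_1}=y_{C_2}\) for \(\cY\), then \(n_\beta(C_1)=n_\beta(C_2)\) for \(\cY'\) and all \(\beta\ne0\).
\end{proposition}

\begin{proof}
Let \(\theta\colon A\to A'\) be an isomorphism of the main atoms over a common field \(\Omega\). Restriction to a fiber identifies \(A/\Ann(\pt)\) with \(H^{\mathrm{ev}}(S)\otimes\Omega\). On the cotangent spaces of these quotients, \(\theta\) induces an automorphism \(\bar\theta\) of \(E_{10}\otimes\Omega\). It preserves the isotropic cone, which consists of the elements of square zero.

Let \(C\) be good for both fibrations, with class \(\gamma\in H^2(B)\), and put \(A_C=A/\Ann(\gamma)\). The algebra \(A(\cY)/\Ann(\gamma)\) is the image of the restriction to \(Y=f^{-1}(C)\), divided by the radical of the Poincar\'e pairing on this image. The image contains \(P\), and hence \(\fa\), because \(P\cup P=P^\vee\) by the Hodge index theorem. So the radical lies in \(\fb\) and meets \(\fa\) trivially.

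As in the previous proof, \(A_C\) therefore has a splitting whose first ideal is \(\fa\). The kernel of multiplication by \(\varepsilon\) from \(P\) to \(P^\vee\) is \(\Omega\varepsilon\). So \(P\cap\fj=0\), and the image of \(\sigma\) in \(\fm/\fj\) is \(P\).

Through \(\theta\), the fibration \(\cY'\) gives a second splitting of \(A_C\), with projection \(\sigma'\) and image \(P'\). The two elements \(\varepsilon\) agree, as both come from a class in \(H^2(B)\) of degree \(1\) on \(C\). We claim that \(P=P'\) in \(\fm/\fj\). For \(x\in P\), the element \(z=x-\sigma'(x)\) lies in \(P\) by Lemma~\ref{lem:commute}. Modulo \(\fs\), we have \(\sigma'(x)\varepsilon=x\sigma'(\varepsilon)=x\varepsilon\). So \(z\varepsilon=0\), and \(z\) is a multiple of \(\varepsilon\). As \(\sigma'(z)=0\), we get \(z=0\). Thus \(P\subseteq P'\), and the claim follows by symmetry.

It follows that \(\theta(x)\equiv\bar\theta(x)+\ell_C(x)\varepsilon\) modulo \(\fj\), for a linear form \(\ell_C\) on \(E_{10}\otimes\Omega\). Note that \(\fj\fm^2=0\) and \(\varepsilon^2=0\) in \(A_C\). For isotropic \(x\), we also have \(\varepsilon\star\bar\theta(x)^{\star2}=0\), and therefore
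\[
\theta(\gamma\star x^{\star3})=\gamma\star\bar\theta(x)^{\star3}.
\]
By Lemma~\ref{lem:split}, \(\gamma\star x^{\star3}\) is \(y_C(x)\) times the class of a point of \(\cY\), and similarly for \(\cY'\). Neither \(\theta\) nor \(\bar\theta\) depends on \(C\). So the two cubic forms of \(\cY'\) agree on the isotropic cone. Evaluate them at an isotropic \(x\in E_{10}\otimes\IC\) with \(x.\beta\ne0\), and compare the coefficients of \(Q^\beta\).
\end{proof}

\section{Nodal divisors}\label{sec:nodal}

Here we prove three properties of the moduli space \(M\). Seven general members of a very ample multiple of \(\lambda\) cut out a surface disjoint from the boundary. So \(D.D'.\lambda^7\) is defined for divisors \(D,D'\) on \(M_1\). We rescale intersection numbers so that \(\lambda^9=1\). The divisor of a modular form of weight \(k\) then has degree \(D.\lambda^8=k\).

We need two kinds of modular forms of weight \(4\) on the period domain of \(N\). The form of Borcherds \cite{Bor} vanishes exactly on the hyperplanes of the Coble vectors, to order \(1\). Next, let \(V\subseteq E_{10}/2E_{10}\) be a \(5\)-dimensional subspace spanned by mutually orthogonal colors. It contains \(16\) colors. Kond\=o's form \(F_V\) \cite{Kon} vanishes exactly on the hyperplanes of the nodal vectors with color in \(V\), to order \(1\).

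\begin{proposition}\label{prop:negative}
Every component \(D\) of \(\cN_t\) satisfies \(D.\cN_t.\lambda^7<0\).
\end{proposition}

\begin{proof}
Let \(\nu_0\) and \(\nu_1\) be the degrees of \(\cN_t\) for even and odd \(t\). Borcherds' form gives \(\Delta\equiv4\lambda\). In particular, the Coble hyperplanes of the second kind have total degree at most \(2\).

If \(r\in V\), dividing \(F_V\) by the equation of \(\cD\) and restricting gives a form of weight \(5\). Its divisor consists of \(15\) even nodal divisors and the Coble hyperplanes of the second kind. Hence \(3\le15\nu_0\le5\). If \(r\notin V\), then \(V\) contains eight even and eight odd colors, so \(8\nu_0+8\nu_1=4\). Thus
\[
255\nu_0\ge51,\qquad240\nu_1\ge40 .
\]

Each hyperplane has normal class \(-\lambda\). So \(\cN_t^2.\lambda^7=-\cN_t.\lambda^8+x_t\), where \(x_t\) is the sum of the numbers \(D.D'.\lambda^7\) over ordered pairs of distinct components of \(\cN_t\).

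If \(w,w'\) have the same color and cut out distinct hyperplanes which meet, then they are orthogonal. So \((w\pm w')/2\) are Coble vectors. Their hyperplanes have the same intersection, and they determine \(\{\pm w,\pm w'\}\). Writing \(\Delta=\sum m_DD\) with \(m_D\le2\), we get
\[
\sum_{t\ne r}x_t\le\sum_{D\ne D'}m_Dm_{D'}\,D.D'.\lambda^7=\Delta^2.\lambda^7+\sum_Dm_D^2\,D.\lambda^8\le16+8=24 .
\]
Hence the sum of the numbers \(\cN_t^2.\lambda^7\) over the even colors is negative, and so is the sum over the odd colors. By Lemma~\ref{lem:orbits}, the number \(D.\cN_t.\lambda^7\) depends only on the parity of \(t\), and the claim follows.
\end{proof}

We recall how symmetroids appear on \(M\). Choose isotropic vectors \(F_1,\dots,F_{10}\in E_{10}\) with \(F_i.F_j=1\) for \(i\ne j\), such that the Fano class \(H=\frac13\sum F_i\) has color \(r\). Put
\[
h=\pi^*H+2w_0,\qquad e_i=\tfrac12\big(\pi^*(H-2F_i)+w_0\big).
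\]
For a web \(W\), the K3 cover of \(R(W)\) is the resolution of the symmetroid \cite{Cos}. Here \(H\) is the Pl\"ucker class, \(h\) is the plane class of the symmetroid, and the \(e_i\) are the curves over the nodes. These classes span \(E_{10}(2)\oplus\IZ w_0\) over \(\IQ\). By the Torelli theorem, \(M\) is therefore birational to the moduli space of symmetroids with ordered nodes. Reordering the nodes gives a subgroup \(\mathfrak S_{10}\subseteq\Sp\).

Write \([ijkl]\) for the determinant of four nodes. For distinct indices, the \emph{cross-ratio}
\[
u=\frac{[ijkm][ijln]}{[ijlm][ijkn]}
\]
is a rational function on \(M\), and \(1-u\) is again a cross-ratio.

\begin{proposition}\label{prop:units}
The cross-ratios generate the field \(\IC(M)\). Their divisors on \(M_1\) are combinations of the \(\cN_t\).
\end{proposition}

\begin{proof}
Take a period outside \(\Delta\) and all \(\cN_t\). A root \(v\in E_{10}\) of color \(r\) has \(H.v\equiv0\) modulo \(4\). Moreover \(H.v\neq0\), since the roots of \(H^\perp\) are the \(F_i-F_j\). A non-zero \(v\) with \(v^2\ge0\) has \(|H.v|\ge3\). By the argument for \eqref{eq:v}, no root of the Picard lattice is orthogonal to \(\pi^*H\). So we may take \(\pi^*H\) ample, and then every curve on the K3 surface has degree at least \(3\).

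The roots \(e_i\) have degree \(4\), so they are disjoint \((-2)\)-curves. From \(5h=\pi^*H+2\sum e_i\) and \(h.e_i=0\), we see that \(h\) is nef, so it has four independent sections. The class
\[
h-e_i-e_j-e_k-e_l=\pi^*(F_i+F_j+F_k+F_l-H)
\]
has degree \(4\) and square \(-4\), so it is not effective. Thus no determinant \([ijkl]\) vanishes, and the cross-ratios are units at our period.

A transposition sends \(u\) to \(1/u\), and it preserves each of the two components of the Coble divisor of \(M\) by Lemma~\ref{lem:orbits}(2). So \(u\) has order zero along them. Lemma~\ref{lem:orbits}(3) now gives the second claim.

The cross-ratios determine the ten nodes up to projective equivalence. The nodes determine the symmetroid, since a second quartic singular at all of them would make \(4h-2\sum e_i=-2w_0\) effective, although this class has degree \(0\). So the cross-ratios separate general points of \(M\), which gives the first claim.
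\end{proof}

\begin{proposition}\label{prop:aut}
An automorphism of \(\overline M\) which preserves the Coble divisor belongs to \(\Sp\).
\end{proposition}

\begin{proof}
Suppose that an element of \(\Gamma\) fixes exactly a hyperplane of \(\cD\). Up to sign, it is an involution of \(N\) whose \((-1)\)-eigenlattice is negative definite of rank at most \(2\). It extends to \(\Lambda\) by the identity on \(E_{10}(2)\). So this eigenlattice is \(2\)-elementary, hence isometric to \(A_1\) or \(A_1^2\), and the hyperplane is a Coble hyperplane. Conversely, each Coble hyperplane is fixed by the product of the reflections in its one or two pairs of Coble vectors. So \(\cD\to M\) is branched exactly along the Coble divisor in codimension \(1\), with index \(2\).

After removing subsets of codimension at least \(2\), the domain \(\cD\) is still simply connected, so it is the universal cover with this branching. Hence the automorphism lifts, and the lift extends to an automorphism \(g\) of the bounded domain \(\cD\). It normalizes \(\Gamma/\pm1\). As \(w_0^\perp\) has odd rank, \(g\) is induced by a rational isometry of \(w_0^\perp\) \cite{Borel}.

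The complement of \(w_0\) in \(I\) is \(I_0=\sU^2\oplus\langle-1\rangle^6\oplus\langle-2\rangle\). In \(I_0\), the two kinds of Coble hyperplanes have normal vectors of norm \(-1\) and \(-2\). These norms differ modulo squares, so \(g\) permutes the vectors of norm \(-1\). They generate \(I_0\), so \(g\in\mathrm O(I_0)\). The discriminant group of \(I_0\) has order \(2\). Therefore \(g\) extends to \(I\) and comes from \(O\).
\end{proof}

\section{Reye congruences in the Grothendieck ring}\label{sec:proof}

We now combine the previous sections.

\begin{proof}[Proof of Theorem~\ref{thm:L}]
Let \(k_0\subseteq\IC\) be a countable algebraically closed field over which \(\cS_\rho\to M_1\) is defined. We assume that \(S\) is the fiber over a point lying on no proper subvariety defined over \(k_0\). This point, the relation \(S\approx S'\), and a \((-2)\)-curve on \(S'\) are defined over a finitely generated extension of \(k_0\).

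Spreading out and extending scalars to \(\IC\), we get a smooth variety \(U\) with two smooth families of nodal Enriques surfaces. They satisfy the same relation in \(K_0(\Var/U)\), and their fibers over one point are \(S\) and \(S'\). After a finite \'etale cover, they have period maps to \(M_1\), the first of which is dominant.

Let \(Z\) be the normalization of the closure of the image of \(U\) in \(\overline M\times\overline M\), with projections \(p\) and \(p'\). It suffices to show that \(Z\) is the graph of an element of \(\Sp\).

\smallskip
\emph{Step 1. Both projections are finite and surjective.}
Take a curve in \(U\). After a finite base change, both families have semistable minimal models over a smooth projective curve \(C\). The canonical bundle formula has no discriminant part, and its moduli part is the Hodge bundle of the K3 covers \cite{Fuj}. So the two models have
\[
\kappa=\deg K_C+p^*\lambda.C,\qquad\kappa'=\deg K_C+p'^*\lambda.C .
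\]
These numbers agree by Proposition~\ref{prop:hodge}. This applies to every curve meeting a certain dense open subset of \(Z\), so \(p^*\lambda\equiv p'^*\lambda\). The sum of the two classes is ample, hence each of them is ample. So \(p\) and \(p'\) are finite. Since \(p\) is dominant, both are surjective.

\smallskip
\emph{Step 2. The nodal divisors of the second family are Galois invariant.}
For each color \(t\neq r\), choose a chamber with a simple root of color \(t\), and let \(\rho_t\) be its Weyl vector. Choose a normal variety \(Z_1\), finite and surjective over \(Z\), such that
\begin{itemize}
\item the generic point of \(Z_1\) lifts to \(U\);
\item over this point, the first family is the pullback of \(\cS_\rho\), and the second is the pullback of \(\cS_{\rho_t}\) for every \(t\);
\item \(p\colon Z_1\to\overline M\) is Galois, with group \(G\).
\end{itemize}
We keep the names \(p,p'\) for the induced maps to \(M_1\). They are defined outside a subset of dimension at most \(1\). We claim that the divisor \(p'^*\cN_t\) is \(G\)-invariant.

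Let \(\Sigma\subseteq Z_1\) be the preimage under \(p\) of the intersection of seven general members of a very ample multiple of \(\lambda\). It is a normal projective surface with an action of \(G\), and both maps to \(M_1\) are defined on it. Let \(B\to\Sigma\) be an equivariant resolution. Let \(\cY\) and \(\cY'\) be resolutions of the pullbacks \(p^*\cS_\rho\) and \(p'^*\cS_{\rho_t}\) to \(B\). We choose them to be isomorphisms over the smooth loci, and we choose the first to be \(G\)-equivariant. They are related marked Enriques fibrations.

Let \(C\) be a general member of any very ample linear system on \(\Sigma\), and let \(g\in G\). By Bertini's theorem and Lemma~\ref{lem:family}(1), the curves \(C\) and \(gC\) are good for both fibrations. The group \(G\) acts on \(\cY\) and preserves the marking, so \(y_C=y_{gC}\) for \(\cY\). By Proposition~\ref{prop:NL}, we have \(n_\beta(C)=n_\beta(gC)\) for \(\cY'\).

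We compute this number for the simple root \(\beta\) of color \(t\). By Lemma~\ref{lem:family}(2), a stable map of class \(\beta\) lies over a point of \(\cN_t\). As \(C\) is general, this point is not on \(\Delta\), and it lies on a single hyperplane \(w^\perp\) of color \(t\). The root \((\pi^*\beta+w)/2\) has degree \(1\) with respect to \(\pi^*\rho_t\), so it is a \((-2)\)-curve on the K3 cover. Its image is a \((-2)\)-curve of class \(\beta\), and this is the only stable map of class \(\beta\) to the fiber. The curve deforms exactly as far as \(w\) stays orthogonal to the period. So the moduli space is the scheme \(C\times_{M_1}\cN_t\), which has the expected dimension \(0\), and
\[
n_\beta(C)=C.p'^*\cN_t .
\]

Therefore the divisor \(D=p'^*\cN_t|_\Sigma\) satisfies \(g^*D\equiv D\). By Step~1, Bertini's theorem and Proposition~\ref{prop:negative}, \(D\) has negative degree on each of its components. So their intersection matrix is negative definite. Write \(D-g^*D=D_1-D_2\), with \(D_1\) and \(D_2\) effective and without common components. Then \(D_1^2=D_1.D_2\ge0\), and \(D_1\) is supported on \(D\). So \(D_1=0\), and then \(D_2=0\). Since \(\Sigma\) is general, the claim follows.

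\smallskip
\emph{Step 3. The correspondence is a change of marking.}
Let \(u\) be the pullback under \(p'\) of a non-constant cross-ratio, and let \(g\in G\). By Step~2 and Proposition~\ref{prop:units}, the divisors of \(u\) and \(1-u\) on the normal projective variety \(Z_1\) are \(G\)-invariant. So \(g^*u=cu\) and \(1-g^*u=c'(1-u)\) for constants \(c,c'\). This forces \(c=c'=1\).

As the cross-ratios generate \(\IC(M)\), the map \(p'\) is \(G\)-invariant, so it factors through \(p\). Hence \(p\colon Z\to\overline M\) has degree \(1\). After Step~1 the two families play symmetric roles, so \(p'\) has degree \(1\) as well. Both maps are finite and \(\overline M\) is normal, so \(Z\) is the graph of an automorphism of \(\overline M\).

Apply Lemma~\ref{lem:coble} to general arcs through general points of the Coble divisor. After a ramified base change, the generic points of these arcs lift to \(U\). We find that the automorphism preserves the Coble divisor, and Proposition~\ref{prop:aut} finishes the proof.
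\end{proof}

\section{Cremona transforms of symmetroids}\label{sec:cremona}

It remains to realize every change of marking by a birational map of double solids. We follow Coble \cite{Cob}.

\begin{lemma}\label{lem:cremona}
General points of \(M\) in the same \(\Sp\)-orbit give birational Artin--Mumford solids.
\end{lemma}

\begin{proof}
The \(45\) roots \(F_i-F_j\) and the \(210\) roots \(F_i+F_j+F_k+F_l-H\) represent all even colors, so their transvections generate \(\Sp\). The first \(45\) only reorder the nodes.

The reflection in \(\pi^*(F_1+\dots+F_4-H)=h-e_1-\dots-e_4\) sends \(h\) to \(3h-2(e_1+\dots+e_4)\). This class is cut out by the cubics which are singular at the first four nodes. So the new symmetroid is the image of the old one under the cubic Cremona transformation centered at these nodes.

Place the four nodes at the coordinate points. The equation \(\Phi\) of the symmetroid then has degree at most \(2\) in each variable, and its transform has equation
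\[
\Phi'(x)=(x_0x_1x_2x_3)^2\,\Phi(x_0^{-1},x_1^{-1},x_2^{-1},x_3^{-1}).
\]
The extra factor is a square, so the Cremona transformation lifts to a birational map of the double covers.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If \(X(W)\) and \(X(W')\) are birational, then \(R(W)\cong R(W')\) by Proposition~\ref{prop:approx} and Theorem~\ref{thm:L}.

Conversely, suppose that \(R(W)\cong R(W')\), and order the nodes of both symmetroids. The two periods in \(\cD\) are equivalent under \(\mathrm O(N)\). As \(W\) is very general, \(\pm w_0\) are the only nodal vectors orthogonal to its period, so the periods are equivalent under \(O\). By Lemma~\ref{lem:cremona} and its proof, the symmetroids are related by cubic Cremona transformations, and the solids are birational.

Finally, \(\Sp\) acts freely on a very general orbit in \(M\). Two Artin--Mumford solids are isomorphic exactly when their symmetroids are projectively equivalent, that is, when the corresponding points of \(M\) differ by \(\mathfrak S_{10}\). The number of isomorphism classes is therefore
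\[
\frac{|\Sp|}{10!}=\frac{2^{16}\cdot3^5\cdot5^2\cdot7\cdot17}{2^8\cdot3^4\cdot5^2\cdot7}=13056.\qedhere
\]
\end{proof}

\end{document}
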